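\documentclass[10pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cf}{\mathfrak{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\half}{\tfrac12}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{The third moment of quadratic $L$-functions over number fields:\\
a square-root error term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that, over every number field, the smoothed cubic moment of the central values of quadratic $L$-functions is the sum of a main term, a secondary term of size $X^{3/4}$, and an error $O(X^{1/2+\ep})$. Over the rationals, this is the smoothed form of the conjectured asymptotic formula, previously known with error $O(X^{2/3+\ep})$. The result is unconditional. It also gives the moment twisted by an arbitrary Dirichlet polynomial of length $X^{1/2-\ep}$, with a power saving.
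\end{abstract}

\tableofcontents

\section{Introduction}

{\bf Statement of the main results.} Let $F$ be a number field, and write $|\mathfrak a|$ for the norm of an ideal $\mathfrak a$. A \emph{quadratic character} is a primitive Hecke character $\chi$ of $F$ with $\chi^2=1$. We denote its conductor by $\cf_\chi$ and its $L$-function, without archimedean factors, by $L(s,\chi)$. Let $\mathscr F$ be the family of all quadratic characters satisfying given local conditions at a finite, possibly empty, set of places. For a square-free ideal $\ell$, consider the series
\[
\mathscr W(w;\ell)=\sum_{\chi\in\mathscr F}L(\half,\chi)^3\,\chi(\ell)\,|\cf_\chi|^{-w},
\]
which converges absolutely for $\Re(w)>1$. Put
\[
P(t)=(1-t)^5(1+t)(1+4t+11t^2+10t^3-11t^4+11t^6-4t^7-t^8).
\]
This polynomial is $1+O(t^3)$, and it is positive for $0<t<1$. Our main result is the following.

\begin{thm}\label{A} --- The function $\mathscr W(w;\ell)$ continues meromorphically to the half-plane $\Re(w)>\half$. Its only possible singularities there are a pole of order at most seven at $w=1$ and a simple pole at $w=\frac34$. For every $\ep>0$ there is a constant $A$ such that
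\begin{equation}\label{growth}
\sum_{|\ell|\le L}|\mathscr W(w;\ell)|\ll_{\mathscr F,\ep}L^{\frac32+\ep}(1+|w|)^A
\end{equation}
whenever $\half+\ep\le\Re(w)\le2$ and $w$ is at distance at least $\ep$ from $1$ and $\frac34$. Moreover,
\begin{equation}\label{residue}
\Res_{w=3/4}\mathscr W(w;1)=c_{\mathscr F}\,\zeta_F(\half)^7\prod_{\p}P\big(|\p|^{-1/2}\big),
\end{equation}
where $c_{\mathscr F}$ is a computable constant. For every $F$, there are local conditions for which $c_{\mathscr F}\neq0$.
\end{thm}

In particular, the pole at $w=\frac34$ occurs for some family over $F$ if and only if $\zeta_F(\half)\ne0$. From Theorem \ref{A} we deduce the asymptotic formula.

\begin{thm}\label{B} --- Let $W$ be a smooth function with compact support in $(0,\infty)$. There are polynomials $Q_\ell$ of degree at most six and constants $R_\ell$, independent of $X\ge1$, such that
\[
\sum_{\chi\in\mathscr F}L(\half,\chi)^3\chi(\ell)\,W\Big(\frac{|\cf_\chi|}{X}\Big)
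=X\,Q_\ell(\log X)+R_\ell\,X^{\frac34}+E(X;\ell),
\]
where, for every $\ep>0$ and $L\ge1$,
\[
\sum_{|\ell|\le L}|E(X;\ell)|\ll_{\mathscr F,W,\ep}X^{\frac12+\ep}L^{\frac32+\ep}.
\]
In particular, $E(X;1)\ll X^{\frac12+\ep}$. The constant $R_1$ is the product of \eqref{residue} and $\int_0^\infty W(x)x^{-1/4}\,dx$.
\end{thm}

If the cube is multiplied by $\sum_{|\ell|\le L}a_\ell\chi(\ell)|\ell|^{-1/2}$, with arbitrary bounded coefficients on square-free ideals, the total error is therefore $O(X^{1/2+\ep}L^{1+\ep})$. This saves a power of $X$ as soon as $L\le X^{1/2-\delta}$. The limiting length $X^{1/2}$ is that of a fourth $L$-function.

\vskip5pt
{\bf Relation to previous work.} Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predicted the main term of every moment of the quadratic family over $\mathbb Q$, with an error term of square-root size. Diaconu, Goldfeld and Hoffstein \cite{DGH} found that the third moment should also contain a term of size $X^{3/4}$; see \cite{DT} for the resulting conjecture for higher moments. With smooth weights, an error term $O(X^{1/2+\ep})$ is known for the first moment \cite{Y1} and the second moment \cite{Sono}.

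The third moment was first evaluated by Soundararajan \cite{Sound}. The error exponent for the smoothed sum was lowered to $\frac45$ in \cite{DGH} and to $\frac34$ by Young \cite{Y3}. Zhang \cite{Zha} computed the secondary term conditionally, and the polynomial $P$ is his. The existence of this term was proved by Diaconu \cite{Dia} over $\mathbb F_q(x)$, and by Diaconu and Whitehead \cite{DW} over $\mathbb Q$, in both cases with error exponent $\frac23$. For the family $\{\chi_{8d}\}$, with $d$ odd, positive and square-free, the residue at $w=\frac34$ is evaluated in \cite{DW} and is non-zero. Theorem \ref{B} shows that this family has no further term above the square-root threshold. We know of no earlier result exhibiting the secondary term over a number field other than $\mathbb Q$.

Over $\mathbb F_q(x)$, topological methods give the main term of any fixed moment once $q$ is large enough \cite{BDPW,MPPRW}. Those methods do not apply to number fields. We prove nothing here about moments of order four or more, or about the cubic moment with a sharp cutoff.

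We use the Weyl group multiple Dirichlet series of type $D_4$, constructed in \cite{DGH} and \cite{CG1}. Its $p$-part is taken from \cite{Dia}, and the formulas we need are recalled in the appendix. Two ideas from \cite{Dia,DW} are essential to us. One is to sieve this series down to square-free conductors. The other is to restore the full $p$-part at primes where the sieve creates no twist. The only other substantial input is the quadratic large sieve of Heath-Brown \cite{HB}, extended to number fields by Goldmakher and Louvel \cite{GL}.

\vskip5pt
{\bf Overview of the argument.} The $D_4$ series depends linearly on a vector in a three-dimensional space attached to each prime. The functional equations act on these vectors by explicit matrices. The proof has three steps.
\begin{itemize}
\item[$*$] We express the vector that detects square-free conductors in terms of the $p$-part and two quadratic twists. This writes $\mathscr W(w;1)$ as a sum of twisted series $Z(w;1,h_1,h_2)$, with coefficients of size
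\[
|h_1|^{-\frac12-2\Re(w)}\,|h_2|^{-1-3\Re(w)}.
\]
The expected exponent of $|h_2|$ is $-3\Re(w)$, and this is what stops the argument of \cite{Dia,DW} at $\Re(w)=\frac23$. The additional factor $|h_2|^{-1}$ comes from a cancellation in the $p$-part; see Lemma \ref{coeffs}.

\item[$*$] The functional equation $w\mapsto1-w$ mixes the twists, and the mixed terms have conductors that are too large for our purpose. We diagonalize it at each prime. The resulting series have conductor exactly $|h_1|^4|h_2|^6$; see Lemma \ref{eigen}. The eigenvectors play the role of the twisted $p$-parts of \cite{CG2}.

\item[$*$] On the line $\Re(w)=\half$, the convexity bound for this conductor is $|h_1||h_2|^{3/2}$. By treating the sum over $h_1$ as a fourth $L$-function and applying the large sieve, we save $|h_1|^{1/2}$ on average; see Proposition \ref{key}. The sums over both $h_1$ and $h_2$ then converge for $\Re(w)>\half$.
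\end{itemize}

\section{Notation and preliminaries}\label{prelim}

Fix a sufficiently large absolute constant $q_0\ge5$. Let $S$ be a finite set of places containing the archimedean places, the primes above $2$, the primes of norm less than $q_0$, and the places at which $\mathscr F$ is restricted. We take $S$ so large that the ring $\mathcal O_S$ of $S$-integers is principal. Unless stated otherwise, ideals are integral and prime to $S$, and $\p$ is a prime outside $S$. In formulas local at $\p$ we write
\[
q=|\p|,\qquad t=q^{-1/2}.
\]
A superscript $S$ on an $L$-function means that the Euler factors at $S$ are removed. Implied constants may depend on $F$, $S$ and $\ep$, but never on $\p$.

\subsection{Quadratic characters}

We use a version of the construction of Fisher and Friedberg \cite{FF}. Let $R=\prod_{\q\in S}F_\q^\times/F_\q^{\times2}$. Since $\mathcal O_S$ is principal, class field theory shows that $\mathcal O_S^\times/\mathcal O_S^{\times2}$ injects into $R$. Choose a complement $R_0$ of its image. For each ideal $\mathfrak a$, the ideal $\mathfrak a\mathcal O_S$ has a generator $\pi_{\mathfrak a}$, unique up to squares of units, whose class $[\mathfrak a]$ lies in $R_0$. Through the homomorphism $\mathfrak a\mapsto[\mathfrak a]$, the characters $\psi$ of $R_0$ are precisely the quadratic characters of $F$ unramified outside $S$.

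For square-free $v$, let $\chi_v$ be the character attached to $F(\sqrt{\pi_v})$. Every quadratic character can be written uniquely as $\chi=\psi\chi_v$, and $v$ is the part of its conductor outside $S$. Prescribing the components of $\chi$ at $S$ is equivalent to prescribing $\psi$ and $[v]$. For coprime square-free $u$ and $v$, we have $\chi_{uv}=\chi_u\chi_v$, and Hilbert's reciprocity law gives
\begin{equation}\label{recip}
\chi_v(u)=b([u],[v])\,\chi_u(v),
\end{equation}
where $b$ is the product of the Hilbert symbols at $S$. The function $b$ is bimultiplicative.

Quadratic characters have root number $1$, so
\begin{equation}\label{FE}
L^S(s,\chi)=\gamma_S(s,\chi)\,|v|^{\frac12-s}\,L^S(1-s,\chi)\qquad(\chi=\psi\chi_v).
\end{equation}
The factor $\gamma_S(s,\chi)$ depends only on $s$, $\psi$ and $[v]$. It is an exponential times $\prod_{\q\in S}L_\q(1-s,\chi)/L_\q(s,\chi)$. Hence it is holomorphic for $\Re(s)<1$, it has polynomial growth in closed vertical strips of this half-plane, and it does not vanish for $0<\Re(s)<1$.

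\subsection{The large sieve}

The quadratic large sieve (\cite[Theorem 1]{HB} for $\mathbb Q$, and \cite[Theorem 1.1]{GL} in general) states that
\[
\sum_{|v|\le Q}\Big|\sum_{|u|\le N}a_u\chi_v(u)\Big|^2\ll(QN)^\ep(Q+N)\sum_{|u|\le N}|a_u|^2,
\]
with $u$ and $v$ square-free. The characters of \cite{GL} agree with the $\chi_v$ up to finitely many fixed twists, which does not affect the inequality. Writing an arbitrary ideal as $\mathfrak n=g^2u$ and applying Minkowski's inequality in $g$, we obtain
\begin{equation}\label{LS}
\sum_{|v|\le Q}\Big|\sum_{|\mathfrak n|\le N}a_{\mathfrak n}\chi_v(\mathfrak n)\Big|^2\ll(QN)^\ep(Q+N)\,N\max|a_{\mathfrak n}|^2 .
\end{equation}
The approximate functional equation expresses $L^S(\half,\psi\chi_v)^2$ in terms of Dirichlet polynomials of length $Q^{1+\ep}$. As in \cite[Theorem 2]{HB}, it follows from \eqref{LS} that
\begin{equation}\label{FM}
\sum_{|v|\le Q}\big|L^S(\half,\psi\chi_v)\big|^4\ll Q^{1+\ep}.
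\end{equation}

\section{Multiple Dirichlet series}\label{MDS}

A \emph{local vector} at $\p$ is a formal linear combination
\[
V=V^{\one}\one+V^\xi\xi+V^\eta\eta
\]
with complex coefficients. We regard the spans of $\{\one,\xi\}$ and $\{\one,\eta\}$ as algebras with unit $\one$, in which $\xi^2=\one$ and $\eta^2=\one$. For $\bs=(s_1,\dots,s_4)$, the $p$-part recalled in the appendix defines a local vector $f_\p(\bs)$. Its coordinates are $f^{\one},f^\xi,f^\eta$, evaluated at $z_j=q^{-s_j}$.

Let $h$ be a square-free ideal, let $\bV=(V_\p)_{\p\mid h}$ be a family of local vectors, and let $\Psi$ be a function on $R_0\times R_0$. Put $V_\p=f_\p(\bs)$ for $\p\nmid h$. When all $\Re(s_j)$ are large, define
\begin{equation}\label{defZ}
Z(\bs;\Psi,\bV)=\sum_{u,v}\Psi([u],[v])\,\chi_v(u)\prod_{\p\mid u}V_\p^\xi\prod_{\p\mid v}V_\p^\eta\prod_{\p\nmid uv}V_\p^{\one},
\end{equation}
the sum being over coprime square-free $u$ and $v$. This is linear in $\Psi$ and in each $V_\p$. Choosing $V_\p=f_\p(\bs)$ at a prime $\p\mid h$ has the same effect as removing $\p$ from $h$.

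\subsection{Functional equations and analytic continuation}

For $i\le3$, let $\sigma_i$ replace $(s_i,s_4)$ by $(1-s_i,\,s_4+s_i-\half)$. Let
\[
\sigma_4\bs=(s_1+s_4-\half,\ s_2+s_4-\half,\ s_3+s_4-\half,\ 1-s_4).
\]
These reflections generate the Weyl group of $D_4$. Define operators $\mathsf X(y)$ and $\mathsf Y(y)$ on local vectors by
\begin{equation}\label{XY}
\begin{aligned}
\mathsf X(y)\xi&=y\,\xi,&\qquad \mathsf X(y)V&=\frac{\one-ty\,\eta}{\one-ty^{-1}\eta}\,V\quad(V\in\mathbb C\one+\mathbb C\eta),\\
\mathsf Y(y)\eta&=y\,\eta,&\qquad \mathsf Y(y)V&=\frac{\one-ty\,\xi}{\one-ty^{-1}\xi}\,V\quad(V\in\mathbb C\one+\mathbb C\xi).
\end{aligned}
\end{equation}
Then $\mathsf X(y)^{-1}=\mathsf X(1/y)$ and $\mathsf Y(y)^{-1}=\mathsf Y(1/y)$. Put
\[
M_i(s)=\mathsf Y(q^{\frac12-s})\quad(i\le3),\qquad M_4(s)=\mathsf X(q^{\frac12-s}).
\]
These operators are holomorphic for $\Re(s)<1$. The identities \eqref{PQ} and \eqref{PQFE} say that
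\begin{equation}\label{localFE}
M_j(s_j)f_\p(\bs)=f_\p(\sigma_j\bs).
\end{equation}
For a root $a=\sum n_j\alpha_j$ of $D_4$, where $\alpha_4$ is the central simple root, put $a(\bs)=\sum n_j(s_j-\half)$. The product
\[
\varpi(\bs)=\prod_a\big(a(\bs)-\half\big)
\]
over all $24$ roots is invariant under the Weyl group.

\begin{prop}\label{cont} --- The function $\varpi(\bs)Z(\bs;\Psi,\bV)$ is entire, and has polynomial growth when $\Re(\bs)$ is bounded. For $1\le j\le4$,
\begin{equation}\label{globalFE}
Z(\bs;\Psi,\bV)=Z\big(\sigma_j\bs;\ \Gamma_j(s_j)\Psi,\ M_j(s_j)\bV\big).
\end{equation}
Here $M_j(s_j)$ acts on each $V_\p$ with $\p\mid h$, and $\Gamma_j(s)$ is a linear operator independent of $h$ and $\bV$. The operator $\Gamma_j(s)$ is holomorphic for $\Re(s)<1$, has polynomial growth in closed vertical strips there, and is invertible for $0<\Re(s)<1$.
\end{prop}

\begin{proof} We follow the argument of \cite{DGH,CG1}. Suppose first that $\Psi(r,r')=\psi(r)\varphi(r')$, with $\psi$ a character and $\varphi$ arbitrary. Such functions span the space of all $\Psi$. Summing over $u$ gives
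\begin{equation}\label{vsum}
Z(\bs;\Psi,\bV)=\sum_v\varphi([v])\prod_{\p\mid v}V_\p^\eta\prod_{\p\nmid v}\big(V_\p^{\one}+\chi(\p)V_\p^\xi\big),\qquad\chi=\psi\chi_v.
\end{equation}
Insert the first identity in \eqref{PQ} at the primes $\p\nmid h$. Then \eqref{vsum} becomes a sum over ideals $d$ prime to $h$. Each term is the product of $|d|^{-s_4}$, the polynomials $P_l$ at the prime powers $\p^l\parallel d$, the local factors at $h$, and three $L$-functions $L^S(s_i,\chi)$ with their Euler factors at $h$ removed. For a suitable absolute constant $C$, this sum converges, away from the poles $s_i=1$, in the region
\[
\Re(s_1),\Re(s_2),\Re(s_3)>-1,\qquad\Re(s_4)>C.
\]

Apply \eqref{FE} and \eqref{PQFE} in the variable $s_i$, for some $i\le3$. The primes not dividing $h$ contribute $|d|^{1/2-s_i}$, which replaces $s_4$ by $s_4+s_i-\half$. Let $\p\mid h$ and $y=q^{1/2-s_i}$. If $\p\mid v$, this prime contributes the factor $y$ through the conductor. If $\p\nmid v$, it contributes
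\[
\frac{1-\chi(\p)ty}{1-\chi(\p)t/y}
\]
through its missing Euler factor. Together, these replace $V_\p$ by $\mathsf Y(y)V_\p$. Finally, $\varphi([v])$ is multiplied by $\gamma_S(s_i,\chi)$, and this defines $\Gamma_i(s_i)$. We have proved \eqref{globalFE} for $j\le3$ on a non-empty open set.

For $j=4$, take instead $\Psi(r,r')=\varphi(r)\psi(r')$ and sum over $v$ first. By \eqref{recip}, the map $v\mapsto\psi(v)\chi_v(u)$ is given by a quadratic character $\chi'$. Its conductor outside $S$ is $u$, and its components at $S$ depend only on $\psi$ and $[u]$. Thus
\begin{equation}\label{usum}
Z(\bs;\Psi,\bV)=\sum_u\varphi([u])\prod_{\p\mid u}V_\p^\xi\prod_{\p\nmid u}\big(V_\p^{\one}+\chi'(\p)V_\p^\eta\big).
\end{equation}
The second identities in \eqref{PQ} and \eqref{PQFE} now give, in the same way, the continuation to the region $\Re(s_4)>-1$, $\Re(s_1),\Re(s_2),\Re(s_3)>C$, and the equation \eqref{globalFE} for $j=4$.

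It remains to continue $\varpi Z$. Bochner's theorem \cite{Boh} extends a holomorphic function on a connected tube to the convex hull of the tube. The extension omits every value that the original function omits. Hence it preserves boundedness, and therefore also polynomial growth. For fixed $h$, there is consequently a largest convex open set $\Omega\subset\mathbb R^4$, containing the bases of the two regions above, over which all the functions $\varpi Z(\,\cdot\,;\Psi,\bV)$ extend with polynomial growth.

Since $\Gamma_j(s_j)$ and $M_j(s_j)$ are holomorphic for $\Re(s_j)<1$, the right-hand side of \eqref{globalFE} extends these functions over $\sigma_j(\Omega\cap\{x_j>0\})$. This set meets $\Omega$ in a non-empty convex set, on which the two definitions agree. By maximality, it is contained in $\Omega$. For large $N$, every point in the Weyl group orbit of $(N,N,N,N)$ is reached by a sequence of reflections $\sigma_j$, each applied at a point with $x_j>\half$. So $\Omega$ contains all these orbits, and their convex hull is $\mathbb R^4$.
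\end{proof}

\subsection{Restriction to the central line}

Write $Z(w;\Psi,\bV)$ for the value at $\bs=(\half,\half,\half,w)$, and put
\[
z=q^{-w},\qquad y=q^{\frac12-w}=z/t.
\]
On this line, $\varpi$ is a non-zero constant multiple of
\[
\Pi(w)=w^8(1-w)^8\big(w-\tfrac14\big)\big(w-\tfrac34\big)=\Pi(1-w).
\]
Hence $\Pi(w)Z(w;\Psi,\bV)$ is entire. Apply in turn $\sigma_4$, $\sigma_1\sigma_2\sigma_3$, $\sigma_4$, $\sigma_1\sigma_2\sigma_3$, $\sigma_4$. The reflected variable is $w$ at each step except the third, where it is $2w-\half$. With
\[
\mathsf U(y)=\mathsf Y(y)^3\,\mathsf X(y),\qquad \mathsf T(y)=\mathsf U(1/y)^{-1}\,\mathsf X(y^2)\,\mathsf U(y),
\]
the first two steps, and then all five, give
\begin{align}
Z(w;\Psi,\bV)&=Z\big((1-w,1-w,1-w,2w-\half);\ \Gamma'(w)\Psi,\ \mathsf U(y)\bV\big),\label{halfFE}\\
Z(w;\Psi,\bV)&=Z\big(1-w;\ \Gamma(w)\Psi,\ \mathsf T(y)\bV\big).\label{fullFE}
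\end{align}
The operator $\Gamma'(w)$ is holomorphic and invertible near $w=\frac34$. The operator $\Gamma(w)$ is holomorphic for $\Re(w)<\frac34$, with polynomial growth in closed vertical strips.

On the central line we use the basis
\[
e_0=(\one-t\xi)^{-3},\qquad e_1=\xi e_0,\qquad e_2=\eta.
\]
For $V=V_0e_0+V_1e_1+V_2e_2$ and a quadratic character $\chi$, put
\[
\langle V,\chi\rangle_\p=\begin{cases}V_2&\text{if }\p\mid\cf_\chi,\\ V_0+\chi(\p)V_1&\text{otherwise.}\end{cases}
\]
If $\Psi(r,r')=\psi(r)\varphi(r')$, then \eqref{vsum} becomes
\begin{equation}\label{central}
Z(w;\Psi,\bV)=\sum_v\varphi([v])\,L^S(\half,\chi)^3\prod_\p\langle V_\p,\chi\rangle_\p,\qquad\chi=\psi\chi_v.
\end{equation}
For pairwise coprime square-free ideals $c_0,c_1,c_2$, let $Z(w;c_0,c_1,c_2)$ be the series with $h=c_0c_1c_2$ and $V_\p=e_i$ for $\p\mid c_i$. Here $\Psi$ is suppressed from the notation. Expanding the remaining $p$-parts, we find
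\begin{equation}\label{dsum}
Z(w;c_0,c_1,c_2)=\sum_{\substack{d=vd_1^2\\(d,\,c_0c_1c_2)=1}}\varphi([c_2v])\,\chi(c_1)\,L^S(\half,\chi)^3\,\frac{P_d(\chi)}{|d|^{w}},\qquad\chi=\psi\chi_{c_2v}.
\end{equation}
In this formula $v$ is square-free, and $P_d(\chi)$ is the product over $\p^l\parallel d$ of $P_l(t,t,t)$ if $l$ is odd, and of $P_l(\chi(\p)t,\chi(\p)t,\chi(\p)t)$ if $l$ is even. By \eqref{Pbound},
\begin{equation}\label{Pd}
P_d(\chi)\ll|d_1|^{\frac12+\ep}.
\end{equation}
Together with \eqref{FM}, this shows that \eqref{central} and \eqref{dsum} converge absolutely, and are valid, for $\Re(w)>1$.

\section{Poles of multiple Dirichlet series and their residues}

For a local vector $V$, put $V'=\mathsf U(\sqrt t\,)V$ and
\[
\lambda_\p(V)=(1-t)^7(1-t^2)\big(V'^{\,\one}+V'^{\,\eta}\big).
\]

\begin{prop}\label{poles} --- The pole of $Z(w;\Psi,\bV)$ at $w=1$ has order at most seven. There is a non-zero linear form $\kappa$, independent of $h$ and $\bV$, such that
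\[
\Res_{w=3/4}Z(w;\Psi,\bV)=\kappa(\Psi)\,\zeta^S_F(\half)^7\prod_{\p\mid h}\lambda_\p(V_\p).
\]
Moreover, at $w=\frac34$ we have $\lambda_\p(f_\p)=1$ and $\lambda_\p(e_0+ze_2)=P(t)$.
\end{prop}

\begin{proof} In \eqref{usum}, a pole at $s_4=1$ arises only when $\chi'$ is trivial, that is, when $u=1$ and $\psi=1$. Let
\[
\Delta(s_1,s_2,s_3)=\zeta_F^S(2s_1+2s_2+2s_3-1)\prod_{1\le i\le j\le3}\zeta_F^S(s_i+s_j),
\]
and let $\Delta_\p$ be its Euler factor at $\p$. Let $m(\Psi)$ be the mean value of $\Psi(1,\cdot)$ multiplied by $\Res_{s=1}\zeta^S_F(s)$. By \eqref{resid},
\begin{equation}\label{res1}
\Res_{s_4=1}Z(\bs;\Psi,\bV)=m(\Psi)\,\Delta\prod_{\p\mid h}\frac{(1-t^2)\big(V_\p^{\one}+V_\p^\eta\big)}{\Delta_\p}.
\end{equation}
This holds first for large $\Re(s_1),\Re(s_2),\Re(s_3)$, and then everywhere by meromorphic continuation.

Eight factors of $\varpi$ vanish at $(\half,\half,\half,1)$. Let $N(\bs)$ be the product of these factors and $Z(\bs;\Psi,\bV)$; it is holomorphic near this point. At $\bs=(\half+\delta,\half+\delta,\half+\delta,1)$, one of the eight factors extracts the residue \eqref{res1}, which is $O(\delta^{-6})$. The other seven contribute $O(\delta^7)$. Thus $N(\half,\half,\half,1)=0$, which proves the first assertion.

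The only factor of $\varpi$ vanishing at $(\frac14,\frac14,\frac14,1)$ is $s_4-1$. At this point $\Delta=\zeta_F^S(\half)^7$ and $\Delta_\p=(1-t)^{-7}$. Since $y=\sqrt t$ at $w=\frac34$, the formula for the residue follows from \eqref{halfFE} and \eqref{res1}, with
\[
\kappa(\Psi)=\half\,m\big(\Gamma'(\tfrac34)\Psi\big).
\]
This form is non-zero because $\Gamma'(\frac34)$ is invertible. The equality $\lambda_\p(f_\p)=1$ follows from \eqref{localFE} and \eqref{resid}.

At $y=\sqrt t$, the two multipliers in \eqref{XY} are $(1+t)\one+\sqrt t\,\eta$ and $(1+t)\one+\sqrt t\,\xi$. Consequently the values of $\lambda_\p$ at $\one$, $\xi$, $\eta$ are $(1-t)^7(1-t^2)$ times
\[
1+7t+13t^2+7t^3+t^4,\qquad t(3+7t+3t^2),\qquad\sqrt t\,(1+t)(1+6t+t^2),
\]
respectively. Compare \cite[Proposition 4.1]{Dia}. Substituting
\[
e_0=\frac{(1+3t^2)\one+(3t+t^3)\xi}{(1-t^2)^3},\qquad z=t^{3/2},
\]
gives $\lambda_\p(e_0+ze_2)=P(t)$.
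\end{proof}

\section{Sieving}

Write the $p$-part on the central line as $f_\p=f_0e_0+f_1e_1+f_2e_2$. With $\mathscr D=(1-z^2)^7(1-qz^4)$, the formulas \eqref{centre} give
\begin{equation}\label{f012}
\begin{aligned}
\mathscr Df_0&=1+7z^2+7z^4+z^6+t^2z^2(6+28z^2+14z^4),\\
\mathscr Df_1&=-tz^2\big(14+t^2+(28+7t^2)z^2+(6+7t^2)z^4+t^2z^6\big),\\
\mathscr Df_2&=z\,(1+7z^2+7z^4+z^6).
\end{aligned}
\end{equation}

\begin{lem}\label{coeffs} --- For $\Re(w)\ge\half$ we have
\[
e_0+ze_2=\alpha_\p f_\p+\beta_\p e_1+\gamma_\p e_2,
\]
where $\alpha_\p,\beta_\p,\gamma_\p$ are holomorphic functions of $w$ satisfying
\[
\alpha_\p=1+O(|z|^2+q|z|^4),\qquad\beta_\p\ll t|z|^2,\qquad\gamma_\p\ll t^2|z|^3.
\]
\end{lem}

\begin{proof} We have $|z|\le t$ and $q\ge q_0$, so $|\mathscr Df_0-1|\le\half$. Take $\alpha_\p=1/f_0$, $\beta_\p=-f_1/f_0$, and
\[
\gamma_\p=z-\frac{f_2}{f_0}=\frac{t^2z^3(6+28z^2+14z^4)}{\mathscr Df_0}.
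\]
The estimates can now be read off from \eqref{f012}.
\end{proof}

Fix $\Psi(r,r')=\psi(r)\varphi(r')$. For square-free $\ell$, define
\[
Z_0(w;\ell)=\sum_v\varphi([v])\,\chi(\ell)\,L^S(\half,\chi)^3\,|v|^{-w},\qquad\chi=\psi\chi_v.
\]
Extend $\beta$ and $\gamma$ multiplicatively to square-free ideals, and put $\alpha^{(c)}=\prod_{\p\nmid c}\alpha_\p$. By Lemma \ref{coeffs}, this product converges absolutely for $\Re(w)>\half$. It is bounded on $\Re(w)\ge\half+\ep$, uniformly in $c$.

\begin{lem}\label{sieve} --- For $\Re(w)>1$,
\begin{equation}\label{sieved}
Z_0(w;\ell)=\sum_{h_1,h_2}\alpha^{(\ell h_1h_2)}\,\beta(h_1)\,\gamma(h_2)\,Z(w;1,\ell h_1,h_2),
\end{equation}
the sum being over all $h_1,h_2$ for which $\ell h_1h_2$ is square-free.
\end{lem}

\begin{proof} The series $Z_0(w;\ell)$ is the right-hand side of \eqref{central} with $V_\p=e_1$ for $\p\mid\ell$, and $V_\p=e_0+ze_2$ for all other $\p$. Substitute Lemma \ref{coeffs} at each $\p\nmid\ell$ and expand the product over $\p$. Let $h_1$ and $h_2$ be the products of the primes at which the second and third terms are chosen. For fixed $v$, the sum of the absolute values of the terms in this expansion is $O(|v|^{-\Re(w)+\ep})$. By \eqref{FM}, we may therefore sum over $v$ first, and this gives \eqref{sieved}.
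\end{proof}

\section{Estimates}

We begin by diagonalizing the functional equation \eqref{fullFE}. Define
\[
E_1(y)=y\,\mathsf U(y)^{-1}\xi,\qquad E_2(y)=y^3\,\mathsf U(y)^{-1}\big(\eta-ty^{-2}\one\big).
\]

\begin{lem}\label{eigen} --- The vectors $E_1$ and $E_2$ are holomorphic in $w$ for $\Re(w)>0$, and
\begin{equation}\label{eigenFE}
\mathsf T(y)E_1(y)=y^4E_1(1/y),\qquad\mathsf T(y)E_2(y)=y^6E_2(1/y).
\end{equation}
For $\half\le\Re(w)\le1+\ep$, their coordinates in the basis $e_0,e_1,e_2$ satisfy, up to factors $q^{O(\ep)}$,
\begin{equation}\label{Ebound}
E_1=\big(O(t),O(1),O(t)\big),\qquad E_2=\big(O(1),O(1),O(1)\big).
\end{equation}
For $\Re(w)=\half$, the vectors $f_\p,E_1,E_2$ form a basis, and
\begin{equation}\label{invert}
e_1=O(1)f_\p+O(1)E_1+O(t^2)E_2,\qquad e_2=O(1)f_\p+O(1)E_1+O(1)E_2.
\end{equation}
\end{lem}

\begin{proof} We have $\mathsf X(y^2)\xi=y^2\xi$. Since $\eta-ty^{-2}\one=\eta(\one-ty^{-2}\eta)$, we also have
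\[
\mathsf X(y^2)\big(\eta-ty^{-2}\one\big)=\eta-ty^2\one.
\]
These two identities give \eqref{eigenFE}.

Define $\mu_0,\mu_1,\nu_0,\nu_1$ by
\[
\mu_0\one+\mu_1\xi=\Big(\frac{\one-ty^{-1}\xi}{\one-ty\,\xi}\Big)^3,\qquad
\nu_0\one+\nu_1\eta=\frac{\one-ty^{-1}\eta}{\one-ty\,\eta}.
\]
Their denominators are powers of $1-t^2y^2=1-z^2$, which does not vanish for $\Re(w)>0$. From $\mathsf U(y)^{-1}=\mathsf X(y)^{-1}\mathsf Y(y)^{-3}$ we obtain
\begin{align*}
E_1&=y\mu_1\nu_0\,\one+\mu_0\,\xi+y\mu_1\nu_1\,\eta,\\
E_2&=(\nu_1-ty\mu_0\nu_0)\,\one-t\mu_1\,\xi+(\nu_0-ty\mu_0\nu_1)\,\eta.
\end{align*}
In the range $\half\le\Re(w)\le1+\ep$ we have $|y|\le1$ and $t/|y|\le q^\ep$. So, up to factors $q^{O(\ep)}$,
\[
\mu_0,\nu_0\ll1,\qquad\mu_1,\nu_1\ll t/|y|.
\]
The change of basis is
\[
\one=(1+3t^2)e_0-(3t+t^3)e_1,\qquad\xi=(1+3t^2)e_1-(3t+t^3)e_0,
\]
and \eqref{Ebound} follows.

If $\Re(w)=\half$, then $|y|=1$, so that $\mu_0,\nu_0=1+O(t^2)$ and $\mu_1,\nu_1\ll t$. Using \eqref{f012} for $f_\p$, we see that the matrix expressing $f_\p,E_1,E_2$ in terms of $e_0,e_1,e_2$ is $I+B$, where $B=O(t)$. The entry of $B$ giving the $e_2$-coordinate of $E_1$ is $y\mu_1\nu_1=O(t^2)$. As $q\ge q_0$, the inverse matrix is $I-B+O(t^2)$. This proves \eqref{invert}.
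\end{proof}

The next lemma is where the large sieve enters. For $D\ge1$, let $Z_D(w;c_0,c_1,c_2)$ be the part of \eqref{dsum} in which $|v|$ lies in a fixed subinterval of $[D,2D)$, with $d_1$ unrestricted. By \eqref{Pd}, it is holomorphic for $\Re(w)>\frac34$.

\begin{lem}\label{bilinear} --- Let $|\varphi|\le1$, let $\delta>0$, and let $\sigma=\Re(w)\ge\frac34+\delta$. Uniformly in $c_0$,
\[
\sum_{|c_1|\le K}\ \sum_{|c_2|\le N}|Z_D(w;c_0,c_1,c_2)|\ll_{\delta,\ep}(KND)^\ep\,N\Big(K^{\frac12}D^{1-\sigma}+KD^{\frac34-\sigma}\Big).
\]
\end{lem}

\begin{proof} Remove the absolute values by inserting coefficients of modulus one depending on $c_1$ and $c_2$, and fix $d_1$. In \eqref{dsum}, the ideal $c_1$ occurs only through the factor
\[
\chi(c_1)=\psi(c_1)\chi_{c_2}(c_1)\chi_v(c_1)
\]
and through coprimality conditions. The condition $(c_1,v)=1$ is enforced by $\chi_v(c_1)$, and the others do not involve $v$. Hence, by \eqref{Pd}, the terms with this $d_1$ contribute
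\[
\ll|d_1|^{\frac12-2\sigma+\ep}D^{-\sigma}\sum_{|c_2|\le N}\ \sum_{\substack{|v|\le2D\\(v,c_2)=1}}\big|L^S(\half,\psi\chi_{c_2v})\big|^3\,\Big|\sum_{|c_1|\le K}\theta(c_1,c_2)\chi_v(c_1)\Big|,
\]
where $|\theta|\le1$ and $\theta$ is independent of $v$.

Apply H\"older's inequality with exponents $\frac43$ and $4$. By \eqref{FM} and the divisor bound, the sum of the fourth powers of the $L$-values is $O((ND)^{1+\ep})$. For each fixed $c_2$, apply \eqref{LS} to the square of the sum over $c_1$. This bounds the sum of the fourth powers of the character sums by $(KD)^\ep N(D+K^2)K^2$. The double sum is therefore
\[
\ll(KND)^\ep\,ND^{\frac34}\big(D^{\frac14}K^{\frac12}+K\big).
\]
The sum over $d_1$ converges because $\sigma\ge\frac34+\delta$.
\end{proof}

We can now prove the main estimate. In it, the ideals $h_1$ and $h_2$ are coprime and square-free.

\begin{prop}\label{key} --- For every $\ep>0$ there is a constant $A$ such that, for $\half\le\Re(w)\le2$ and $H_1,H_2\ge1$,
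\[
\sum_{|h_1|\le H_1}\ \sum_{|h_2|\le H_2}\big|\Pi(w)Z(w;1,h_1,h_2)\big|\ll_{\Psi,\ep}H_1^{\frac32+\ep}H_2^{\frac52+\ep}(1+|w|)^A.
\]
\end{prop}

\begin{proof} Throughout the proof, the notation $\lll$ allows factors $(H_1H_2)^{O(\ep)}$ and a fixed power of $1+|w|$.

\emph{Step 1.} Let $\mathscr Z(w;\Psi;h_1,h_2)$ be the product of $\Pi(w)$ and the series with $V_\p=E_1(y)$ for $\p\mid h_1$ and $V_\p=E_2(y)$ for $\p\mid h_2$. It is holomorphic for $\Re(w)>0$, with polynomial growth in closed vertical strips. We claim that
\begin{equation}\label{claim}
\sum_{|h_1|\le H_1}\ \sum_{|h_2|\le H_2}|\mathscr Z(w;\Psi;h_1,h_2)|\lll H_1^{\frac32}H_2^{\frac52}\qquad(\Re(w)=\half).
\end{equation}
Put $C=|h_1|^2|h_2|^3$, and suppress $h_1,h_2$ from the notation. By \eqref{fullFE} and \eqref{eigenFE},
\[
\mathscr Z(w;\Psi)=C^{1-2w}\mathscr Z\big(1-w;\Gamma(w)\Psi\big)\qquad\big(\tfrac14<\Re(w)<\tfrac34\big).
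\]
Let $\Re(w)=\half$. Integrate $\mathscr Z(w+s;\Psi)C^se^{s^2}/s$ along the lines $\Re(s)=\pm\frac18$, and apply the functional equation on the left line. After shifting to the right, we obtain
\begin{equation}\label{AFE}
\mathscr Z(w;\Psi)=\frac1{2\pi i}\int_{(\frac12+\ep)}\Big\{\mathscr Z(w+s;\Psi)+C^{1-2w}\mathscr Z\big(1-w+s;\Gamma(w-s)\Psi\big)\Big\}\,C^se^{s^2}\frac{ds}s.
\end{equation}
Here $|C^{1-2w}|=1$. Expand $\Gamma(w-s)\Psi$ in a fixed basis of functions $\psi(r)\varphi(r')$. The coefficients are holomorphic for $\Re(s)>0$, have polynomial growth, and do not depend on $h_1,h_2$. The two terms in \eqref{AFE} can therefore be treated in the same way. Write $w'$ for $w+s$ or $1-w+s$, as the case may be.

Expand each $E_1$ and $E_2$ in the basis $e_0,e_1,e_2$. Then $\mathscr Z(w')/\Pi(w')$ becomes a linear combination of the series $Z(w';c_0,c_1,c_2)$, where
\[
h_1=a_0a_1a_2,\qquad h_2=b_0b_1b_2,\qquad c_i=a_ib_i.
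\]
For $\frac34\le\Re(w')\le1+\ep$, the coefficients are holomorphic in $w'$, and by \eqref{Ebound} they are $\lll|a_0a_2|^{-1/2}$. Restrict to dyadic ranges $|a_i|\asymp A_i$ and $|b_i|\asymp B_i$, so that
\[
A_0A_1A_2\ll H_1,\qquad B_0B_1B_2\ll H_2.
\]
Put $K=A_1B_1$ and $N=A_2B_2$. There are $O(A_0B_0)$ choices of $c_0$, and each triple $(c_0,c_1,c_2)$ arises from $O((H_1H_2)^\ep)$ factorizations. On the line $\Re(w')=1+\ep$, split \eqref{dsum} into the parts with $|v|>K^2$ and $|v|\le K^2$.

For the first part, we stay on this line. Apply Lemma \ref{bilinear}, with $\ep/2$ in place of $\ep$, and sum over dyadic $D\ge K^2$. The sum over $c_1,c_2$ is $\lll NK^{1/2}$. Since $|C^s|\lll H_1H_2^{3/2}$, this part contributes to \eqref{claim}
\[
\lll H_1H_2^{\frac32}\cdot(A_0A_2)^{-\frac12}\cdot A_0B_0\cdot A_2B_2\,(A_1B_1)^{\frac12}
\ll H_1H_2^{\frac32}\,(A_0A_1A_2)^{\frac12}B_0B_1B_2\ll H_1^{\frac32}H_2^{\frac52}.
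\]

The second part is holomorphic for $\Re(w')>\frac34$, so we may move its contour to $\Re(w')=\frac34+\ep$. Lemma \ref{bilinear}, summed over dyadic $D\le K^2$, bounds the sum over $c_1,c_2$ by $\lll NK$. On the new line $|C^s|\lll H_1^{1/2}H_2^{3/4}$. This part therefore contributes
\[
\lll H_1^{\frac12}H_2^{\frac34}\cdot A_0B_0\,NK\ll H_1^{\frac32}H_2^{\frac74}.
\]
In both cases the integral over $s$ converges because of the factor $e^{s^2}$. This proves \eqref{claim}.

\emph{Step 2.} We keep $\Re(w)=\half$, and substitute \eqref{invert} at every prime dividing $h_1h_2$. Factor $h_1=a_0a_1a_2$ and $h_2=b_0b_1b_2$, where now the indices $0,1,2$ record whether $f_\p$, $E_1$ or $E_2$ is chosen. A prime at which $f_\p$ is chosen drops out of the twisting ideal. Thus
\[
|\Pi(w)Z(w;1,h_1,h_2)|\lll\sum_{\substack{h_1=a_0a_1a_2\\h_2=b_0b_1b_2}}\frac{|\mathscr Z(w;\Psi;a_1b_1,a_2b_2)|}{|a_2|}.
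\]
Sum over $h_1$ and $h_2$. By \eqref{claim}, each dyadic range contributes
\[
\lll A_0B_0\,A_2^{-1}(A_1B_1)^{\frac32}(A_2B_2)^{\frac52}\ll H_1^{\frac32}H_2^{\frac52}.
\]
This is the required bound on the line $\Re(w)=\half$.

\emph{Step 3.} On the line $\Re(w)=2$, Lemma \ref{bilinear} gives the stronger bound $\lll H_1H_2$. For any fixed numbers $\theta(h_1,h_2)$ of modulus one, the finite sum
\[
\sum_{h_1,h_2}\theta(h_1,h_2)\,\Pi(w)Z(w;1,h_1,h_2)
\]
is entire and has polynomial growth in vertical strips. The Phragm\'en--Lindel\"of principle bounds it throughout $\half\le\Re(w)\le2$, uniformly in $\theta$. Taking the supremum over $\theta$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{A}}

The family $\mathscr F$ is a finite disjoint union of families in which all the components at $S$ are prescribed, so it suffices to treat one of these. Such a family consists of the characters $\psi\chi_v$ with $\psi$ and $[v]=r_0$ fixed. On it, the part $\cf_S$ of the conductor at $S$, the Euler factors at $S$, and the values $\chi(\q)$ for finite $\q\in S$ are all constant. We may therefore assume that $\ell$ is prime to $S$. If $\varphi$ is the indicator function of $r_0$, then
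\begin{equation}\label{WZ}
\mathscr W(w;\ell)=c\,|\cf_S|^{-w}Z_0(w;\ell)
\end{equation}
with a constant $c>0$.

Let $\half+\delta\le\sigma=\Re(w)\le2$. By Lemma \ref{coeffs},
\[
\alpha^{(\ell h_1h_2)}\beta(h_1)\gamma(h_2)\ll_{\delta,\ep}|h_1|^{-\frac12-2\sigma+\ep}\,|h_2|^{-1-3\sigma+\ep}.
\]
Multiply \eqref{sieved} by $\Pi(w)$, and sum the absolute values of its terms over $|\ell|\le L$, $|h_1|\asymp H_1$ and $|h_2|\asymp H_2$. Apply Proposition \ref{key}, with $\ell h_1$ as a single variable. The result is
\[
\ll(1+|w|)^A(LH_1H_2)^{O(\ep)}\,(LH_1)^{\frac32}H_2^{\frac52}\,H_1^{-\frac12-2\sigma}H_2^{-1-3\sigma}
\ll(1+|w|)^AL^{\frac32+O(\ep)}H_1^{-2\delta+O(\ep)}H_2^{-3\delta+O(\ep)}.
\]
When $\ep$ is small compared with $\delta$, this is summable over dyadic $H_1$ and $H_2$. Hence the series \eqref{sieved}, multiplied by $\Pi(w)$, converges absolutely and locally uniformly for $\half<\Re(w)\le2$. This continues $\Pi(w)Z_0(w;\ell)$ holomorphically to $\Re(w)>\half$, and it proves \eqref{growth}.

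The only zeros of $\Pi$ in this half-plane are a simple zero at $\frac34$ and a zero of order eight at $1$. By Proposition \ref{poles}, every term of the series just considered vanishes at $w=1$. So the pole of $Z_0(w;\ell)$ at $w=1$ has order at most seven.

The residue at $w=\frac34$ may be computed term by term. By Proposition \ref{poles} and Lemma \ref{coeffs},
\begin{align*}
\Res_{w=3/4}Z_0(w;1)&=\kappa(\Psi)\,\zeta_F^S(\half)^7\prod_{\p\notin S}\big(\alpha_\p+\beta_\p\lambda_\p(e_1)+\gamma_\p\lambda_\p(e_2)\big)\\
&=\kappa(\Psi)\,\zeta_F^S(\half)^7\prod_{\p\notin S}\lambda_\p(e_0+ze_2)
=\kappa(\Psi)\,\zeta_F^S(\half)^7\prod_{\p\notin S}P\big(|\p|^{-1/2}\big).
\end{align*}
Restoring the finitely many non-zero factors at $S$ and using \eqref{WZ}, we obtain \eqref{residue}, with $c_{\mathscr F}$ a positive multiple of $\kappa(\Psi)$.

Finally, as $\psi$ and $r_0$ vary, the corresponding functions $\Psi$ form a basis of the space of functions on $R_0\times R_0$. Since $\kappa\ne0$, the constant $c_{\mathscr F}$ is non-zero for at least one of these families. \qed

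\section{Proof of Theorem \ref{B}}

The Mellin transform $\widehat W(w)=\int_0^\infty W(x)x^{w-1}\,dx$ is entire, and it decays faster than any power of $|w|$ in vertical strips. By Mellin inversion,
\[
\sum_{\chi\in\mathscr F}L(\half,\chi)^3\chi(\ell)\,W\Big(\frac{|\cf_\chi|}X\Big)=\frac1{2\pi i}\int_{(2)}\mathscr W(w;\ell)\,\widehat W(w)X^w\,dw.
\]
We may assume that $\ep<\frac18$. By Theorem \ref{A}, the contour can be moved to $\Re(w)=\half+\ep$. The residue at $w=1$ is $XQ_\ell(\log X)$, with $\deg Q_\ell\le6$. The residue at $w=\frac34$ is $R_\ell X^{3/4}$, where
\[
R_\ell=\widehat W(\tfrac34)\Res_{w=3/4}\mathscr W(w;\ell).
\]
The remaining integral is $E(X;\ell)$, and \eqref{growth} gives
\[
\sum_{|\ell|\le L}|E(X;\ell)|\ll X^{\frac12+\ep}L^{\frac32+\ep}\int_{(\frac12+\ep)}(1+|w|)^A\,|\widehat W(w)|\,|dw|\ll X^{\frac12+\ep}L^{\frac32+\ep}.
\]
This proves the theorem. \qed

\appendix
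\section{Appendix}

We collect the properties of the $p$-part used above. Let
\[
f(z_1,z_2,z_3,z_4;q)=\sum_{k,\,l}a(k,l;q)\,z_1^{k_1}z_2^{k_2}z_3^{k_3}z_4^l
\]
be the rational function attached to $D_4$ by Chinta and Gunnells \cite{CG1}, with $z_4$ at the central node. It is written out in \cite[Appendix B]{Dia}. All the statements below are taken from that appendix, except for \eqref{resid}, which is the local form of the residue formula at the beginning of \cite[Section 4]{Dia}.

Put $|k|=k_1+k_2+k_3$. The function $f$ is symmetric in $z_1,z_2,z_3$. Its explicit form shows that $|a(k,l;q)|\le q^{C(|k|+l)}$ for an absolute constant $C$. The coefficient $a(k,l;q)$ vanishes when $|k|$ and $l$ are both odd. Hence
\[
f=f^{\one}+f^\xi+f^\eta,
\]
where $f^{\one}$ collects the terms with $|k|$ and $l$ even, $f^\xi$ those with $|k|$ odd, and $f^\eta$ those with $l$ odd.

There are polynomials $P_l(z_1,z_2,z_3)$ and $Q_k(z_4)$, depending on $q$, with $P_0=P_1=Q_0=1$ and
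\begin{equation}\label{PQ}
\begin{aligned}
f&=\prod_{i=1}^3(1-z_i)^{-1}\sum_{l\text{ even}}P_l(z_1,z_2,z_3)z_4^l+\sum_{l\text{ odd}}P_l(z_1,z_2,z_3)z_4^l,\\
f&=(1-z_4)^{-1}\sum_{|k|\text{ even}}Q_k(z_4)z_1^{k_1}z_2^{k_2}z_3^{k_3}+\sum_{|k|\text{ odd}}Q_k(z_4)z_1^{k_1}z_2^{k_2}z_3^{k_3}.
\end{aligned}
\end{equation}
They satisfy
\begin{equation}\label{PQFE}
P_l(z_1,z_2,z_3)=(qz_1^2)^{\lfloor l/2\rfloor}P_l\Big(\frac1{qz_1},z_2,z_3\Big),\qquad
Q_k(z_4)=(qz_4^2)^{\lfloor|k|/2\rfloor}Q_k\Big(\frac1{qz_4}\Big).
\end{equation}

With $t=q^{-1/2}$ and $\mathscr D=(1-z^2)^7(1-qz^4)$, the values at $(t,t,t,z)$ are given by
\begin{equation}\label{centre}
\begin{aligned}
\mathscr D\,f^\eta&=z(1+7z^2+7z^4+z^6),\\
\mathscr D\,(1\mp t)^3(f^{\one}\pm f^\xi)&=1+(7\mp14t+6t^2\mp t^3)z^2+7(1\mp4t+4t^2\mp t^3)z^4\\
&\qquad+(1\mp6t+14t^2\mp7t^3)z^6\mp t^3z^8.
\end{aligned}
\end{equation}
For $q\ge5$ and every $\ep>0$, Cauchy's inequality applied to \eqref{centre} gives \cite[Proposition B.1]{Dia}
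\begin{equation}\label{Pbound}
P_l(\pm t,\pm t,\pm t)\ll_\ep q^{\lfloor l/2\rfloor(\frac12+\ep)},
\end{equation}
uniformly in $q$ and $l$. Finally,
\begin{equation}\label{resid}
(1-q^{-1})\,(f^{\one}+f^\eta)(z_1,z_2,z_3,q^{-1};q)=(1-qz_1^2z_2^2z_3^2)^{-1}\prod_{1\le i\le j\le3}(1-z_iz_j)^{-1}.
\end{equation}

\end{document}
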